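\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caT}{\mathcal{T}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\SL}{SL(2;\mathbb{Z})}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{example}[definition]{Example}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\begin{document}

\title{Nearly Fuchsian surface subgroups of mapping class groups\footnote{2020 Mathematics Subject Classification Primary: 32G15; Secondary: 30F60, 57K20, 20F65.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\caT_g$ be the Teichm\"uller space of a closed surface of a fixed, sufficiently large genus. For every $\epsilon>0$ we construct a closed surface subgroup of the mapping class group with an orbit in $\caT_g$ that is $(1+\epsilon)$-bilipschitz to an orbit of a cocompact Fuchsian group in a Teichm\"uller disc. Consequently every closed hyperbolic surface has a finite cover whose marked length spectrum is reproduced, up to a factor $1+\epsilon$, by the growth rates of geodesic-length functions under a subgroup of $\Mod_g$. This is a counterpart of the Kahn-Markovic theorem. The local form of their theorem has no counterpart: we show that in each genus no closed surface follows Teichm\"uller discs on all balls of a large radius. The construction folds four copies of a Teichm\"uller curve and closes the cusps with a pair of commuting multitwists.
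\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

A subgroup of the mapping class group can be studied through the behavior of the geodesic-length functions $\ell_\alpha$ on its orbits. Wolpert's expansions for the gradient and Hessian of $\ell_\alpha$ describe the geometry near the strata of the augmented Teichm\"uller space and lead to a fixed point theorem for groups acting on suitable simplicial complexes, \cite{Wo2}. Together with the theorem of Farb and Masur on higher rank lattices \cite{FM}, this belongs to the rigid side of the subject. We consider the opposite side, the closed surface groups, and ask how precisely the growth of geodesic-length on an orbit can be prescribed.

The model is a Teichm\"uller disc. For $d$ the distance of the hyperbolic plane $\HH$ and $d_T$ the Teichm\"uller distance, a disc is an isometric copy of $(\HH,d/2)$ in $(\caT_g,d_T)$. The stabilizer of a disc may be a lattice, but is never cocompact, \cite{Ma,Ve}. For hyperbolic $3$-manifolds the lack of totally geodesic surfaces is remedied by approximation. Kahn and Markovic showed that every cocompact Kleinian group contains $(1+\epsilon)$-quasi-Fuchsian closed surface groups, \cite{KM1}. Their theorem has been extended to many other uniform lattices \cite{Ha,KLM}, and by Kahn and Wright to Kleinian lattices with cusps, \cite{KW}.

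Closed surface subgroups of mapping class groups have been obtained in several ways. Gonz\'alez-Diez and Harvey used complete curves in moduli space, \cite{GH}. Leininger and Reid amalgamated Veech groups along parabolic subgroups, \cite{LR}. Clay, Leininger and Mangahas found examples whose orbits are quasi-isometrically embedded in Teichm\"uller space, \cite{CLM}. Kent and Leininger found purely pseudo-Anosov examples, \cite{KL}. To our knowledge none of these constructions gives a multiplicative constant tending to one.

\subsection{Growth of geodesic-length on surface subgroups}

The main result is established in Section \ref{compare}. The genus and the base point are independent of $\epsilon$, and there is no additive error.

\begin{theorem*}
There is a $g_0$ such that for each $g\ge g_0$ some point $X\in\caT_g$ has the following property. For every $\epsilon>0$ there are a closed oriented hyperbolic surface $\HH/\Gamma$, a point $p\in\HH$ and an injective homomorphism $\rho:\Gamma\to\Mod_g$ with
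\[
(1-\epsilon)\,d(p,\gamma p)\ \le\ 2\,d_T(X,\rho(\gamma)X)\ \le\ (1+\epsilon)\,d(p,\gamma p)\quad\mbox{for all }\gamma\in\Gamma.
\]
\end{theorem*}

The growth rate of geodesic-length for a mapping class $\phi$ is
\[
\lambda(\phi)=\lim_{j\to\infty}\Bigl(\sup_\alpha\frac{\ell_\alpha(\phi^jX)}{\ell_\alpha(X)}\Bigr)^{1/j}.
\]
It is the largest dilatation of a pseudo-Anosov component of $\phi$, or one if there is no such component. Combining the Theorem with the solution of the Ehrenpreis conjecture \cite{KM2} gives the following.

\begin{corollary*}
Let $g\ge g_0$ and $\epsilon>0$. Every closed hyperbolic surface has a finite cover $\HH/\Gamma$ with an injective homomorphism $\rho:\Gamma\to\Mod_g$ for which
\[
(1-\epsilon)\,\ell(\gamma)\ \le\ 2\log\lambda(\rho(\gamma))\ \le\ (1+\epsilon)\,\ell(\gamma)\quad\mbox{for all }\gamma\in\Gamma,
\]
where $\ell(\gamma)$ is the length of the closed geodesic of $\gamma$.
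\end{corollary*}

\subsection{Closed surfaces and Teichm\"uller discs}

The surfaces of Kahn and Markovic are everywhere close to geodesic planes on large balls, and their global property is deduced from this local one. In Section \ref{nodisc} we find that the local property is impossible in moduli space, even with an arbitrary bounded error.

\begin{theorem*}
Given $g\ge2$ and $K>0$ there is a radius $D$ with the following property. Let $\Gamma$ be a cocompact Fuchsian group and $f:\HH\to\caT_g$ a map equivariant for a homomorphism $\Gamma\to\Mod_g$. There is a ball of radius $D$ on which $f$ is not within distance $K$ of any isometric parameterization of a Teichm\"uller disc.
\end{theorem*}

Our surfaces do follow Teichm\"uller discs on all but a small proportion of the balls of a given radius; see Example \ref{most}. Some exceptional balls are thus unavoidable, and the work is to show that they cause only bounded losses.

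\subsection{The construction and its limitations}

We begin with a torus marked at the points of a square grid, and a cover of its Teichm\"uller curve with two wide cusps. The monodromy of a cusp is a multitwist $T$. A small motion of the marked points carries the grid to a second grid and $T$ to a multitwist $T'$ commuting with $T$. Four copies of the cover are slit from cusp to cusp and joined cyclically, two of them with reversed orientation. Each cusp then has monodromy $TT'T^{-1}T'^{-1}=1$ and can be filled.

Where the orientation reverses the surface is folded, and a path crossing the fold could undo its earlier progress. We choose the motion of the marked points at random and show that this prevents such cancellation. Each crossing of a slit then costs a bounded amount of distance, and crossings are rare.

Several ideas have precedents. Joining Veech groups at their cusps is the method of \cite{LR}, and turning a surface around inside a rank two cusp is a feature of \cite{KW}. Following intersection numbers through a product of multitwists goes back to Ivanov \cite{Iv} and Hamidi-Tehrani \cite{HT}. The comparison of a cusped surface with its compactification is due to Brooks, \cite{Br}. We work with intersection numbers, which govern geodesic-length at large scale; the Hessian estimates of \cite{Wo2} are not needed.

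The result falls short of a full analog of \cite{KM1} in two respects. We do not compute $g_0$ or treat small genus. Also our subgroups are not convex cocompact: every nontrivial element has a pseudo-Anosov component, but some elements are reducible; see Example \ref{reducible}. We do not know whether the main Theorem holds with convex cocompact subgroups.

\section{Preliminaries}

\subsection{Intersection numbers and Teichm\"uller distance}

We write $C,c$ for positive constants that may change from line to line, and $\asymp$ for equality up to a bounded factor. Measured laminations are identified with measured foliations.

Let $A,B$ be multicurves that together fill a surface with marked points. For measured laminations $G,H$ and a mapping class $\phi$ set
\begin{gather*}
\|G\|=i(G,A)+i(G,B),\qquad \|\phi\|=\max_{\|G\|=1}\|\phi G\|,\\
|G-H|=\max_{\|J\|=1}|i(G,J)-i(H,J)|.
\end{gather*}
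The last expression is a metric for the usual topology. Continuity and homogeneity of the intersection number give
\begin{equation}\label{basic}
\begin{gathered}
i(G,H)\le C\|G\|\|H\|,\qquad \bigl|\|G\|-\|H\|\bigr|\le C|G-H|,\\
|\phi G-\phi H|\le\|\phi^{-1}\|\,|G-H|.
\end{gathered}
\end{equation}
At a fixed point $X$ of Teichm\"uller space both geodesic-length and the square root of extremal length are comparable to $\|\ \|$. Kerckhoff's formula \cite{Ke} expresses $e^{2d_T}$ as the maximal ratio of extremal lengths. Hence
\begin{equation}\label{kerck}
d_T(X,\phi X)=\log\|\phi\|+O(1),\qquad \|\phi\|\asymp\|\phi^{-1}\|\asymp\sup_\alpha\frac{\ell_\alpha(\phi X)}{\ell_\alpha(X)}.
\end{equation}
For a multitwist $T=\prod T_\alpha^{n_\alpha}$ about a fixed multicurve, with exponents of any signs, Ivanov's inequality \cite[Lemma 4.2]{Iv} gives
\begin{equation}\label{ivanov}
\Bigl|\,TG-\sum_\alpha|n_\alpha|\,i(G,\alpha)\,\alpha\,\Bigr|\le C\|G\|
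\end{equation}
with $C$ independent of the exponents.

\subsection{The marked torus and the square tessellation}
\label{torus}

For a large even integer $m$ let $F$ be the torus $\RR^2/m\ZZ^2$ marked at the points of $Z=\ZZ^2/m\ZZ^2$. Mapping classes may permute the marked points, so that $\SL\subset\Mod(F)$. For $v\in\RR^2$ let $\caF_v$ be the foliation parallel to $v$ with transverse measure $|v\wedge\cdot\,|$. It depends continuously on $v$, and $w\caF_v=\caF_{wv}$ for $w\in\SL$. For a primitive integer vector it is a multicurve with $m$ components. We use $A=\caF_{e_1}$ and $B=\caF_{e_2}$ to define the norms. Then
\begin{equation}\label{columns}
\|w^{-1}G\|=i(G,\caF_{we_1})+i(G,\caF_{we_2}),
\end{equation}
and $\|w\|$ is comparable to the matrix norm $|w|$. Set
\[
a=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b=\begin{pmatrix}1&0\\-2&1\end{pmatrix},\qquad\mbox{with}\quad (ab)^2=-I.
\]
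The classes $a^m$ and $b^m$ are multitwists about $A$ and $B$ respectively, each with equal exponents on all components.

Identify $\partial\HH$ with the set of directions in $\RR^2$. The regular ideal square with vertices $(1,0),(1,1),(1,2),(0,1)$ and its translates by $\langle a,b\rangle=\Gamma_0(2)$ tessellate $\HH$. The edges correspond to the elements $\pm w$ of this group, the edge of $w$ having the vertices $we_1$ and $we_2$. The sides of the given square are in order $I,a,ab,aba$. The midpoints of the edges $I$ and $w$ are at distance $2\log|w|+O(1)$.

In any surface tiled by squares a {\em gallery} is a sequence of edges in which consecutive edges are distinct sides of a square, and consecutive squares lie on opposite sides of the edge between them. Its {\em length} is the number of squares. A {\em fan} is a gallery whose edges share a vertex, the {\em pivot}. A gallery develops into the ideal tessellation. Its {\em span} is the distance between the midpoints of the first and last developed edges. The span tends to infinity with the length, uniformly, and a fan of length $l\ge1$ has span $2\log l+O(1)$. The developed edges containing a given vertex are consecutive.

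\begin{lemma}\label{leave}
Let a gallery begin at the edge $I$, let $x$ be $e_1$ or $e_2$, and suppose that the initial fan with pivot $x$ has length at most $M$. Every vertex $v\ne\pm x$ of an edge of the gallery satisfies $|x\wedge v|\ge|v|/(3M+3)$.
\end{lemma}
\begin{proof}
For $x=e_1$ the vertex is, up to sign, a nonnegative combination of $e_2$ and $(\pm(M+1),1)$. For $x=e_2$ it is such a combination of $e_1$ and $(1,\pm2(M+1))$.
\end{proof}

\begin{lemma}\label{additive}
Cut a gallery at an edge $e$. Suppose that for each endpoint of $e$, the fan about that endpoint continues for at most $M$ squares on at least one side of $e$. The span of the gallery is the sum of the spans of the two parts up to an error $C(M)$.
\end{lemma}
\begin{proof}
Develop with $e$ as the edge $I$. Let $u$ and $v$ be the longer vertex vectors of the first and last edge. We may assume that both parts have positive length. Then $u$ and $v$ have slopes of opposite signs. By Lemma \ref{leave} each coordinate axis makes an angle at least $c(M)$ with one of them. Thus
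\[
|u\wedge v|=|u_1v_2|+|u_2v_1|\ge c(M)|u||v|.
\]
Up to sign $u\wedge v$ is an entry of the matrix comparing the first and last edge. This gives the lower bound, and the triangle inequality gives the upper bound.
\end{proof}

\section{Two grids in general position}

\subsection{A matching of the grids}

Let $Z'=Z+(\frac12,\frac12)$. Join each point $z$ of $Z\cup Z'$ to the four points $z+\tau/2$, $\tau\in\{\pm1\}^2$. A perfect matching of this bipartite graph assigns to each $z$ its {\em type} $\tau(z)$, where $z+\tau(z)/2$ is the partner of $z$. A {\em line} is a set $z+\ZZ v$ with $z\in Z\cup Z'$ and $v$ a primitive integer vector. It has $m$ points.

\begin{lemma}\label{matching}
For large even $m$ there is a perfect matching with the following properties.
\begin{enumerate}
\item[(i)] Every line contains points of all four types.
\item[(ii)] Let $z,z'\in Z\cup Z'$, let $v'\in\{\pm e_1,\pm e_2\}$, and let $v\in\ZZ^2$ satisfy $v_1v_2\ne0$ and $|v_1|+|v_2|\le3$. The pairs $(\tau(z+tv),\tau(z'+tv'))$, $t\in\ZZ$, take all sixteen values.
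\end{enumerate}
\end{lemma}
\begin{proof}
In the coordinates $(z_1+z_2,z_1-z_2)$ the graph is the standard square grid modulo $(m,m)$ and $(m,-m)$. Begin with the matching that joins $(2i,j)$ to $(2i+1,j)$. Every edge lies in a block $\{2i,\dots,2i+3\}\times\{j,j+1\}$, and the block has a perfect matching containing that edge. So any edge can be inserted by a change inside one block. Fix such a change for each edge.

Propose each edge independently with probability $1/2$. Insert a proposed edge if no other edge within distance $10$ is proposed. The blocks used are disjoint, so the result is a perfect matching. Each edge is inserted with probability at least a constant $c$, and insertions at mutual distance greater than $25$ are independent.

Consider one instance of (ii), with a prescribed pair of types. For all but a bounded number of residues $t$ modulo $m$, the points $z+tv$ and $z'+tv'$ are at distance greater than $30$. We can therefore choose $cm$ residues for which all the points involved are at mutual distance greater than $30$. The prescribed pair is missed with probability at most $e^{-cm}$. The same argument applies to an instance of (i). There are $O(m^4)$ instances, so for large $m$ all hold with positive probability.
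\end{proof}

We fix $m$ and such a matching. From now on constants may depend on this choice.

Move each point of $Z$ at constant speed along the segment to its partner, and extend the motion to an isotopy of the torus. Follow with the translation by $-(\frac12,\frac12)$. The result is a class $h\in\Mod(F)$ acting trivially on the homology of the unmarked torus. For $k=h$ or $h^{-1}$, a lift $\tilde k$ to $\RR^2$ satisfies
\begin{equation}\label{displace}
\tilde k^{-1}z=z+\tfrac12\tau_k(z)+\mbox{constant},\qquad z\in\ZZ^2,
\end{equation}
where $\tau_{h^{-1}}(z)=\tau(z)$ and $\tau_h(z)=\tau(z+(\frac12,\frac12))$.

At intermediate times the moving points avoid all horizontal circles with height in $\frac12\ZZ$. The circles of nonintegral height represent $A$ and those of integral height represent $h^{-1}A$. Thus $A\cup kA$ is a multicurve for $k=h^{\pm1}$. By (i) each circle of integral height divides a row of marked points, so $A$ and $kA$ have no common component. The same holds for $B$. In particular
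\begin{equation}\label{commute}
[a^m,ha^mh^{-1}]=[b^m,hb^mh^{-1}]=1.
\end{equation}

\subsection{Linear laminations}

\begin{definition}
Let $k=h^{\pm1}$ and let $v$ be a primitive integer vector. The $k$-systems of direction $v$ are the straight system $\caF_v$ and the shifted systems $wkA$ with $we_1=\pm v$ and $wkB$ with $we_2=\pm v$, for $w\in\SL$.

For a closed set of directions $\Theta$, the set $\caL_k(\Theta)$ of linear laminations consists of the $\caF_u$ with $u$ of direction in $\Theta$, and the weighted multicurves supported on $w(A\cup kA)$ with $we_1$ of direction in $\Theta$ or on $w(B\cup kB)$ with $we_2$ of direction in $\Theta$.
\end{definition}

Since $a^m$ fixes each curve of $A\cup kA$, the matrix $w$ may be chosen with $|w|\le C|we_1|$, and similarly for $B$. There are thus only finitely many systems of a given direction.

Orient the leaves of a linear lamination $G$ coherently. This gives a class $[G]\in\RR^2$ in the homology of the unmarked torus, defined up to sign, with $[\caF_v]=mv$. Algebraic intersection bounds geometric intersection from below. With the above choice of $w$ we find for linear laminations
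\begin{equation}\label{homology}
\|G\|\asymp|[G]|,\qquad i(G,H),\ i(G,kH)\ \ge\ |[G]\wedge[H]|.
\end{equation}

For an irrational direction no leaf of $\caF_v$ joins two marked points. The foliation is then arational and uniquely ergodic on $F$, and so $i(G,\caF_v)=0$ only if $G$ is a multiple of $\caF_v$, \cite{Re}.

\begin{lemma}\label{attract}
The set $\caL_k(\Theta)$ is closed. Given $\eta>0$, if $w\in\SL$ has sufficiently large norm and both columns have direction in $\Theta$, then for every $G$ the lamination $wG$ is within distance $\eta|w|\|G\|$ of $\caL_k(\Theta)$.
\end{lemma}
\begin{proof}
Suppose that $|w_j|\to\infty$, that $w_j/|w_j|$ converges to a matrix with image $\RR v$, that $G_j$ is bounded, and that $w_jG_j/|w_j|\to G_\infty$. We claim that $G_\infty$ is linear of direction $v$. If $i(H,\caF_v)=0$ then $\|w_j^{-1}H\|=o(|w_j|)$ by (\ref{columns}). Since $i(w_jG_j,H)=i(G_j,w_j^{-1}H)$, we have $i(G_\infty,H)=0$. For an irrational direction take $H=\caF_v$. For a rational direction take for $H$ the components of the multicurve $\caF_v$ and all curves in its complement. It follows that $G_\infty$ is supported on that multicurve. This proves the claim.

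The second assertion follows from the claim by compactness. For the first, the $\caF_u$ form a closed set, so consider a convergent sequence $w_jG_j$ with $G_j$ supported on $A\cup kA$ and $|w_j|\le C|w_je_1|$. By (\ref{homology}) the sequence $|w_j|G_j$ is bounded. After passing to a subsequence, either $w_j$ is constant, or the claim applies with $v$ the limit direction of $w_je_1$. The case of $B$ is the same.
\end{proof}

We call a nonzero $G$ {\em $\eta$-linear over $\Theta$} if it is within distance $\eta\|G\|$ of $\caL_k(\Theta)$. The value of $k$ will be given by the context. By (\ref{basic}) and (\ref{homology}) there are positive constants $\eta_0,c_0$ with the following property. If $G$ is $\eta_0$-linear over $\Theta$, and $Y$ is a system whose direction $y$ satisfies $|u\wedge y|\ge|u||y|/3$ for all $u$ of direction in $\Theta$, then
\begin{equation}\label{apart}
i(G,Y)\ge c_0\|G\|\,|y|.
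\end{equation}

\subsection{Transversality across a fold}

Homology gives no information when two directions agree. This is the case for which the matching was chosen.

\begin{lemma}\label{transverse}
Let $G$ be a nonzero linear lamination for $k$. Let $H$ be a $k^{-1}$-system or a nonzero foliation $\caF_v$. If neither direction is horizontal or vertical, then $i(G,kH)>0$.
\end{lemma}
\begin{proof}
By (\ref{homology}) we may assume that $G$ and $H$ have a common direction $v$. Write $L(z)=v\wedge z$.

First let the direction be irrational, and suppose that $i(\caF_v,k\caF_v)=0$. Then $k\caF_v=t\caF_v$ for some $t>0$. Choose primitive integer vectors $s$ with $L(s)\to0$. By Lemma \ref{matching}(i), for each $s$ there is a point $z$ with $\tau_k(z+s)\ne\tau_k(z)$. Let $\delta$ be the curve surrounding the segment from $z$ to $z+s$. Then $i(\caF_v,\delta)\le2|L(s)|$. Any representative of $k^{-1}\delta$ has a lift enclosing $\tilde k^{-1}z$ and $\tilde k^{-1}(z+s)$. By (\ref{displace})
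\[
i(k\caF_v,\delta)\ge\bigl|L(\tau_k(z+s)-\tau_k(z))\bigr|-2|L(s)|.
\]
The first term is bounded away from zero, because $L$ takes distinct values on the four types. This is a contradiction.

Now let $v$ be a primitive integer vector. We may assume that $G$ is one curve of a $k$-system. A lift of the curve to $\RR^2$ divides the lifted marked points into two sets. For a system of direction $v$ these divisions are given by the sublevel sets of a function $L+\varphi/2$ on $\ZZ^2$. Here $\varphi=0$ for the straight system. For a shifted system, by (\ref{displace}), $\varphi(z)$ is up to a fixed sign a fixed coordinate of $\tau_k(w^{-1}z)$, where $w^{-1}v$ is horizontal or vertical. In the same way the divisions for $kH$ are all those given by the sublevel sets of
\[
f(z)=L(z)+\tfrac12L(\tau_k(z))+\tfrac12\varphi'(\tilde k^{-1}z),
\]
where $\varphi'$ is the corresponding function for $H$.

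It is enough to find $z$ below and $z'$ above a lift of $G$ with $f(z)>f(z')$. For then a lift of $kH$ has $z'$ below it and $z$ above it. There are also points below both lifts and points above both. Two disjoint properly embedded lines cannot produce all four combinations.

Let $\mu=(|v_1|+|v_2|)/2\ge1$. We choose $z$ of the type with $L(\tau_k)/2=\mu$ and $z'$ of the opposite type, so that
\[
f(z)-f(z')=2\mu-L(z'-z)+\tfrac12\bigl(\varphi'(\tilde k^{-1}z)-\varphi'(\tilde k^{-1}z')\bigr).
\]
The last term is at least $-1$. By (i) the prescribed types occur on every level set of $L$. If $\mu\le3/2$, then by (ii) we can prescribe in addition either $\varphi(z)$ or $\varphi'(\tilde k^{-1}z)$, when the function concerned is nonzero. For the latter note that $\tilde k^{-1}$ is a translation on the points of a given type. There are four cases.

Suppose that $G$ belongs to the straight system, with its lift between the levels $t$ and $t+1$. Take $L(z)=t$ and $L(z')=t+1$. If $\mu>1$ the difference is at least $2\mu-2>0$. If $\mu=1$ arrange that the last term is nonnegative, and the difference is at least $1$.

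Suppose that $G$ belongs to a shifted system, with $\{L+\varphi/2<t\}$ below its lift, $t\in\ZZ$. If $\mu\ge2$ take $L(z)=t-1$ and $L(z')=t+1$. The difference is at least $2\mu-3>0$. If $\mu\le3/2$ take both points on the level $t$, with $\varphi(z)=-1$ and $\varphi(z')=1$. The difference is at least $2\mu-1>0$.
\end{proof}

\section{The surface subgroups}

\subsection{The surface and its monodromy}

Let $R$ be a large integer. Take a connected union of $n/2$ squares of the ideal tessellation that contains every gallery of length $R$ beginning at the edge $I$. By adding squares we arrange that $2m$ divides $n$. The union is a polygon with $n+2$ sides. Its vertices are alternately of class $A$, the orbit of $e_1$, and of class $B$, the orbit of $e_2$.

Include the vertices and identify opposite sides. Since $4$ divides $n$, we obtain a closed oriented surface with exactly two vertices, one of each class, with $n$ corners at each. Slit this surface along the edge $I$ and call the result $P$.

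Join four copies $P_0,\dots,P_3$ cyclically, with the right side of the slit in $P_j$ attached to the left side in $P_{j+1}$. The resulting closed oriented surface $\Sigma$ has two vertices with $4n$ corners at each. Realize every square as the regular hyperbolic square with angles $\pi/2n$. Then $\Sigma=\HH/\Gamma$ is a hyperbolic surface, and the tiling lifts to a regular tiling of $\HH$.

We call the lifts of the $P_j$ {\em sheets} and the lifts of the four slit edges {\em bends}. Sheets are convex, with right angles at their vertices. In any gallery consecutive bends are at least $R$ squares apart.

Set $h_0=h_2=1$ and $h_1=h_3=h$, and set $s_0=s_1=1$ and $s_2=s_3=-1$. In each square of $P_j$ label the four corners, counterclockwise from a chosen corner of class $A$, with the conjugates by $h_j$ of
\[
-a^{s_j},\quad b^{s_j},\quad a^{s_j},\quad b^{s_j}.
\]
The product around a square is trivial, since $(ab)^2=-I$. The number $n/2$ of squares in $P_j$ is even, so the product of the labels of $P_j$ at the vertex of class $A$ is $h_ja^{s_jn}h_j^{-1}$. By (\ref{commute}) the full product around this vertex is trivial. The same holds at the other vertex.

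Since $\HH$ is simply connected, we can assign a class $g_e\in\Mod(F)$ to each edge so that $g_e^{-1}g_{e'}$ is the label of the corner whenever $e'$ follows $e$ counterclockwise in a square. Normalize by $g_{e_*}=1$ for a bend $e_*$, and let $p$ be the midpoint of $e_*$. The labels are invariant under $\Gamma$, so
\[
g_{\gamma e}=\rho(\gamma)g_e
\]
defines a homomorphism $\rho:\Gamma\to\Mod(F)$.

The {\em frame} of an edge $e$ in a sheet over $P_j$ is $g_eh_j$. A lamination $G$ is {\em read in the frame} as $(g_eh_j)^{-1}G$. We associate $k=h$ to the sheet if $j$ is even and $k=h^{-1}$ if $j$ is odd. Frames have three properties.

\begin{enumerate}
\item[(F1)] Along a gallery within a sheet, the frame is multiplied on the right by a matrix $w\in\SL$. The columns of $w$ are the vertices of the last edge when the gallery is developed from the edge $I$. For $s_j=-1$ the development is reflected by $\operatorname{diag}(1,-1)$.
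\item[(F2)] On passing to the other sheet at a bend, the frame is multiplied on the right by $k$.
\item[(F3)] At a vertex of class $A$ the multicurves $g_eA$ and $g_ehA$ are the same for the four bends $e$ at the vertex, and similarly for class $B$. We call them the {\em two systems of the vertex}. In a frame of a sheet containing the vertex, they are read as the straight system and a shifted $k$-system, with direction the developed vertex.
\end{enumerate}

\subsection{Growth along a gallery}

Let $\gamma\ne1$. Perturb the geodesic from $p$ to $\gamma p$ so that it avoids the vertices and is transverse to the edges. The edges it crosses, together with $e_*$ and $\gamma e_*$, form a gallery from $e_*$ to $\gamma e_*$. A geodesic subtends an angle less than $\pi$ at a vertex, so every fan in the gallery has length at most $2n+2\le3n$. Let $r\ge2$ be the number of bends in the gallery.

Fix a large constant $M$, to be specified below. A {\em turn} is a maximal fan of length greater than $M$ that contains a bend. A bend contained in no turn is {\em isolated}. Distinct turns share at most one edge. Between consecutive turns or isolated bends there is a {\em passage}, a gallery within one sheet. A passage can have length zero only between two turns, and we then assign it to any sheet containing its edge.

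Let $\Lambda$ be the sum of the spans of the turns and passages. There are at most $2r$ terms.

\begin{lemma}\label{growth}
For a suitable $M$ there is a constant $C$ such that for all sufficiently large $R$ and all $\gamma\ne1$,
\[
\bigl|\,2\log\|\rho(\gamma)\|-\Lambda\,\bigr|\le Cr.
\]
\end{lemma}
\begin{proof}
At each end of a turn or isolated bend we use the frame of the adjoining passage. At the two ends of the gallery we use the sheet not containing the adjacent square. The product of the successive changes of frame is $\rho(\gamma)$, up to factors $h^{\pm1}$ at the ends.

Consider a turn of length $l$, say with pivot of class $A$. Reduce the exponents of the first and last powers of $a$ modulo $m$. The change of frame takes the form
\begin{equation}\label{turn}
\phi_1\,a^{ms}\,(ha^{mt}h^{-1})\,\phi_2,
\end{equation}
with $\phi_1,\phi_2$ in a fixed finite set. The classes $\phi_1$ and $\phi_2^{-1}$ carry $A,hA$ to the two systems of the pivot as read on entry and on exit. Up to a bounded error, $(ms,mt)$ is the chord of an arc of length $l\le3n$ on the boundary of a Euclidean square of side $n$. Hence $|s|+|t|\asymp l$ when $M$ is large. By (\ref{ivanov}) the class (\ref{turn}) has norm at most $Cl$. Together with (F1) and (F2), submultiplicativity now gives the upper bound for $\|\rho(\gamma)\|$.

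For the lower bound we follow the lamination that is read as $\caF_{(1,1)}$ in the first frame. We write $G$ for its reading in the current frame. We will show that, up to factors independent of $R$, a turn multiplies $\|G\|$ by at least $l$ and a passage multiplies it by at least $|w|$. An isolated bend changes it by a bounded factor. By (\ref{kerck}) this suffices.

Let $\Theta$ be the set of directions $v$ with $|v_1|,|v_2|\ge|v|/(3M+3)$. By Lemma \ref{leave}, in a frame of an isolated bend, every vertex of an edge of the adjoining passage has direction in $\Theta$, except for the endpoints of the bend. We establish the following by induction along the gallery.
\begin{enumerate}
\item[(T)] On entry to a turn, $i(G,Y)\ge\kappa\|G\|$ for both systems $Y$ of the pivot, where either $\kappa=\kappa_0$, or $\kappa=\kappa_1$ and the turn has length at least $R/2$.
\item[(B)] On entry to an isolated bend, $G$ is $\eta_1$-linear over $\Theta$.
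\end{enumerate}
The constants are chosen in the following order: $\kappa_0$; then $M$; then an integer $N>M$; then $\kappa_1\le\kappa_0$ and $\eta_1$; and finally a lower bound for $R$. The condition required at the start of the gallery holds for small $\kappa_0$.

\smallskip
{\em Step 1. A turn.} Apply (\ref{ivanov}) to the inverse of (\ref{turn}). The multicurves $A$ and $hA$ have no common component, and one of $|s|,|t|$ is at least $cl$. By (T), the lamination on exit is within distance $C\|G\|$ of a weighted multicurve of norm at least $c\kappa l\|G\|$, supported on the systems of the pivot. For $\kappa l$ large the norm is thus multiplied by at least $c\kappa l$, and on exit
\begin{equation}\label{exit}
G\mbox{ is }\tfrac{C}{\kappa l}\mbox{-linear over the direction of the pivot.}
\end{equation}
The choice of $M$ after $\kappa_0$, and of $R$ after $\kappa_1$, makes $\kappa l$ large and $C/\kappa l\le\eta_0$.

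\smallskip
{\em Step 2. A passage following a turn.} Let $x$ be the pivot and $w$ the matrix of the passage. The turn is a maximal fan, so Lemma \ref{leave} applies with an initial fan of length zero. Each vertex $y\ne\pm x$ of the last edge satisfies $|x\wedge y|\ge|y|/3$. By (\ref{exit}) and (\ref{apart}) its systems satisfy $i(G,Y)\ge c_0\|G\||y|$. By (\ref{columns}) the norm is multiplied by at least $c|w|$.

Suppose that a turn with pivot $y$ comes next. Lemma \ref{leave} for the reversed passage gives
\[
|y|\ge|x\wedge y|\ge\tfrac13|w^{-1}x|\asymp|x\wedge we_1|+|x\wedge we_2|\ge c|w|.
\]
The new norm is at most $C|w|\|G\|$. Thus (T) holds with a constant $\kappa_0$ independent of $M$.

Suppose that an isolated bend comes next. If the passage has length greater than $R/2$, then both columns of $w^{-1}$ have direction in $\Theta$, and Lemma \ref{attract} gives (B) for large $R$. Otherwise the preceding turn has length at least $R/2$, since bends are $R$ apart. The relative error in (\ref{exit}) is then at most $C/\kappa_1R$. The passage multiplies distances by at most $C|w|$ and the norm of $G$ by at least $c|w|$, so the relative error stays of this order. The direction $w^{-1}x$ lies in $\Theta$. Again (B) holds for large $R$.

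\smallskip
{\em Step 3. An isolated bend and the following passage.} By Lemma \ref{attract} the elements of $\caL_k(\Theta)$ of unit norm form a compact set. By Lemma \ref{transverse} there is a constant $c_1=c_1(M)>0$ such that, for all sufficiently small $\eta_1$, condition (B) implies
\[
i(k^{-1}G,\caF_v)=i(G,k\caF_v)\ge c_1\|G\||v|\quad\mbox{for $v$ of direction in }\Theta.
\]
Let $w$ be the matrix of the passage, and first suppose that its length exceeds $N$. Both columns of $w$ have direction in $\Theta$, so by (\ref{columns}) the norm is multiplied by at least $c_1|w|$.

If a turn with pivot $y$ comes next, then in the last frame the columns of $w^{-1}$ lie in the set of directions $\{u:|y\wedge u|\ge|u|/3\}$. For $N$ large in terms of $c_1$, Lemma \ref{attract} shows that the new lamination is $\eta_0$-linear over this set. By (\ref{apart}) condition (T) holds, again with $\kappa_0$ independent of $M$. If an isolated bend comes next, the passage has length at least $R$, and Lemma \ref{attract} gives (B) for large $R$.

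Finally suppose that the passage has length at most $N$. Then $w$ lies in a finite set, and the required growth is automatic. For $R>2N$ a turn of length at least $R/2$ comes next. Its pivot has direction in $\Theta$. Read in the frame just after the bend, its two systems belong to a finite collection of $k^{-1}$-systems, determined by $N$. Apply Lemma \ref{transverse} and compactness to each member of the collection. We obtain $\kappa_1>0$ such that (T) holds when $\eta_1$ is sufficiently small. This completes the induction.
\end{proof}

\subsection{Comparison with the hyperbolic metric}
\label{compare}

\begin{lemma}\label{hyper}
As $R\to\infty$ we have $r/\Lambda\to0$ and $\Lambda/d(p,\gamma p)\to1$, uniformly for $\gamma\ne1$.
\end{lemma}
\begin{proof}
The portion of the gallery between consecutive bends is covered by at most two turns and one passage. One of them has length at least $R/3$, and so has span tending to infinity with $R$. There are $r-1$ such portions, and a turn shares squares with at most four of them. This gives the first assertion.

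Let $d^\circ$ be the span of the whole gallery. The hypothesis of Lemma \ref{additive} holds at an isolated bend by definition. It also holds at the end of a turn: the fan about the pivot stops there, and the fan about the other endpoint does not extend into the turn. Therefore $|d^\circ-\Lambda|\le Cr$. It remains to compare $d^\circ$ with $d=d(p,\gamma p)$.

Remove the vertices of the tiling from $\HH$, and let $ds^\circ$ be the complete conformal hyperbolic metric of the complement. It is invariant under all reflections of the tiling. So each square becomes a regular ideal square, with the same edge midpoints. At a point of distance $\delta$ from the set of vertices, the Schwarz Lemma gives
\begin{equation}\label{schwarz}
ds\le ds^\circ\le\coth(\delta/2)\,ds.
\end{equation}
The developed gallery is convex, and the first inequality gives $d\le d^\circ$.

For the converse, push the geodesic radially out of the unit discs about the vertices. The resulting path runs through the same squares. Fix $\delta_0>1$. By (\ref{schwarz}) its $ds^\circ$-length is at most $\coth(\delta_0/2)\,d+C(\delta_0)\nu$, where $\nu$ is the number of vertices within distance $\delta_0$ of the geodesic. Let $\sigma$ be the side length of the squares, which tends to infinity with $R$. The vertices are at distance at least $\sigma$ from each other and at least $\sigma/2$ from $p$ and $\gamma p$. Hence $\nu\le Cd/\sigma$ for large $R$. Let $R$ and then $\delta_0$ tend to infinity.
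\end{proof}

\begin{theorem}\label{main}
For each $g\ge m^2+1$ there is a point $X\in\caT_g$ with the following property. For every $\epsilon>0$ there are a closed oriented hyperbolic surface $\HH/\Gamma$, a point $p\in\HH$ and an injective homomorphism $\rho:\Gamma\to\Mod_g$ with
\[
\bigl|\,2d_T(X,\rho(\gamma)X)-d(p,\gamma p)\,\bigr|\le\epsilon\,d(p,\gamma p)\quad\mbox{for all }\gamma\in\Gamma.
\]
\end{theorem}
\begin{proof}
For the marked torus $F$ and a fixed point of its Teichm\"uller space, the inequality follows for large $R$ from (\ref{kerck}) and Lemmas \ref{growth} and \ref{hyper}. For $\epsilon<1$ it implies injectivity.

To pass to closed surfaces write $2g-2=m^2q+j$ with $q\ge2$ and $j$ even, $0\le j<m^2$. Prescribe branching of degree $2q$, with the partition $(4,2,\dots,2)$ over $j$ marked points and $(2,\dots,2)$ over the others. Over a torus all branch data with even total ramification are realized by a connected cover, \cite{EKS}. The cover has genus $g$. Every preimage of a marked point is ramified, so quadratic differentials with simple poles pull back to holomorphic differentials. Teichm\"uller maps therefore lift to Teichm\"uller maps, and the cover gives an isometric embedding $\caT(F)\to\caT_g$.

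The elements of $\Gamma$ whose mapping classes lift to the cover form a subgroup of finite index. The lifts form an extension of this subgroup by the finite deck group. The extension maps to $\Mod_g$, injectively on the deck group. The preimage of a torsion-free finite index subgroup of $\Mod_g$ thus projects isomorphically to a finite index subgroup of $\Gamma$. The embedding of Teichm\"uller spaces is equivariant for this subgroup, which has the required property.
\end{proof}

\begin{corollary}
Let $g\ge m^2+1$ and $\epsilon>0$. Every closed hyperbolic surface has a finite cover $\HH/\Gamma$ with an injective homomorphism $\rho:\Gamma\to\Mod_g$ such that $|2\log\lambda(\rho(\gamma))-\ell(\gamma)|\le\epsilon\,\ell(\gamma)$ for all $\gamma\in\Gamma$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to the powers of $\gamma$. By (\ref{kerck}) the inequality holds for the surface of the Theorem, and hence for its finite covers. By \cite{KM2}, any two closed oriented hyperbolic surfaces have finite covers related by a $(1+\epsilon)$-quasiconformal map. Such a map changes geodesic-lengths by a factor of at most $1+\epsilon$, \cite{Wo1}. It remains to decrease $\epsilon$.
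\end{proof}

\begin{example}\label{reducible}
A reducible element.
\end{example}
Consider the loop on $\Sigma$ that crosses $P_0,\dots,P_3$ in order, going around the two vertices alternately. Its monodromy is the commutator of $a^{\pm n}$ and $hb^{\pm n}h^{-1}$. By Lemma \ref{matching}(i), some two adjacent marked points in a row are carried by $h^{-1}$ to a common column. The curve surrounding the segment between them is disjoint from $A$ and from $hB$, and so is fixed by the commutator.

\section{The obstruction to following Teichm\"uller discs}
\label{nodisc}

\subsection{Flat cylinders and extremal length}

In this section constants depend only on the genus $g\ge2$. A Teichm\"uller disc is parameterized by a map $\varphi:\HH\to\caT_g$, of either orientation, with $2d_T(\varphi(x),\varphi(y))=d(x,y)$. Each point of the disc carries a flat metric of unit area. For a simple closed curve $\alpha$ let $M_\alpha$ be the reciprocal of extremal length. Let $\mu_\alpha\le M_\alpha$ be the modulus of the maximal flat cylinder about $\alpha$, or zero if there is none. Moving a distance $D$ in $\HH$ toward the direction of the cylinder multiplies $\mu_\alpha$ by $e^D$.

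We use two known facts. The first is the theorem of Vorobets \cite{Vo}, applied to the orientation double cover. Every such flat metric has a cylinder with area bounded below and circumference bounded above. Extremal length is at least the square of flat length, so the core curve satisfies
\begin{equation}\label{good}
\mu_\alpha\ge c_2\quad\mbox{and}\quad M_\alpha\le C_2\,\mu_\alpha.
\end{equation}
The second is due to Minsky, \cite[Thrms. 4.5, 4.6]{Mi}. If $M_\alpha$ is sufficiently large, there is an annulus about $\alpha$ of modulus at least $cM_\alpha$ that is either a flat cylinder or an expanding annulus. An expanding annulus of width $t$, with inner boundary of length $l$, has modulus at most $C\log^+(t/l)+C$.

\begin{lemma}\label{modulus}
For points $x,y$ of $\HH$ at distance $D$ and a Teichm\"uller disc $\varphi$,
\[
M_\alpha(\varphi(y))\le C_1\bigl(\mu_\alpha(\varphi(y))+M_\alpha(\varphi(x))+D+1\bigr).
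\]
\end{lemma}
\begin{proof}
We only need to bound $\log(t/l)$ for an expanding annulus on $\varphi(y)$. Transport the annulus to $\varphi(x)$ by the affine map. The inner boundary has length at most $l'=e^{D/2}l$, and the distance between the boundaries is at least $t'=e^{-D/2}t$. We may assume that $t'\ge2l'$.

The total cone angle is bounded, so a flat ball of radius $u$ has area at most $Cu^2$. The $u$-neighborhood of the inner boundary therefore has area at most $Cu^2$ for $u\ge l'$. For $u$ the distance to the inner boundary, truncate $\log(u/l')/\log(t'/l')$ to the interval $[0,1]$. This function has Dirichlet integral at most $C/\log(t'/l')$ on the annulus. Hence $M_\alpha(\varphi(x))\ge c(\log(t/l)-D)$.
\end{proof}

\subsection{Escape to the augmentation}

\begin{theorem}\label{escape}
Given $g\ge2$ and $K>0$ there is a radius $D$ such that no map $f:\HH\to\caT_g$ has both of the following properties.
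\begin{enumerate}
\item It is equivariant for a homomorphism from a cocompact Fuchsian group to $\Mod_g$.
\item For each $x\in\HH$ there is a Teichm\"uller disc $\varphi_x$ with $d_T(f(y),\varphi_x(y))\le K$ whenever $d(x,y)\le D$.
\end{enumerate}
\end{theorem}
\begin{proof}
Such a map is bounded on a compact fundamental domain. Its image in moduli space is then relatively compact, and the numbers $M_\alpha(\varphi_x(x))$ are bounded independently of $x$ and $\alpha$.

Increase $C_2$ so that $C_2\ge2C_1$. Call a pair $(x,\alpha)$ {\em good} if (\ref{good}) holds at $\varphi_x(x)$. Good pairs exist. Given one, with cylinder modulus $\mu$, let $y$ be the point at distance $D$ from $x$ toward the direction of the cylinder. The discs $\varphi_x$ and $\varphi_y$ are within distance $2K$ at both $x$ and $y$. By Kerckhoff's formula
\[
M_\alpha(\varphi_y(y))\ge e^{D-4K}\mu\quad\mbox{and}\quad M_\alpha(\varphi_y(x))\le e^{4K}C_2\,\mu.
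\]
Choose $D$ so large that
\[
e^{D-4K}\ge2C_1\bigl(e^{4K}C_2+(D+1)/c_2+2\bigr).
\]
Lemma \ref{modulus} for the disc $\varphi_y$ now gives
\[
\mu_\alpha(\varphi_y(y))\ge\frac{M_\alpha(\varphi_y(y))}{2C_1}\ge2\mu.
\]
Thus $(y,\alpha)$ is good and the modulus has at least doubled. Iteration contradicts the bound of the first paragraph.
\end{proof}

\begin{example}\label{most}
Following Teichm\"uller discs on most balls.
\end{example}
The second condition cannot be relaxed to hold for most $x$. By (F1) each sheet of our surface, with the metric $ds^\circ/2$, embeds isometrically in a Teichm\"uller disc. These embeddings define an equivariant map off the bends. The four bends of $\Sigma$ have total length $O(\log n)$, while the area of $\Sigma$ is comparable to $n$. So for any fixed radius, the proportion of balls that meet a bend tends to zero as $R\to\infty$. By (\ref{schwarz}), on a ball of fixed radius far from the bends the map is arbitrarily close to an isometric parameterization of a Teichm\"uller disc.

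\end{document}
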